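\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}
\newcommand\proof{{\noindent\bf Proof.\ }}
\newcommand\pn[1]{{\mathbb P}^{#1}}
\newcommand\rat{{\mathbb Q}}
\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sN{{\mathcal N}}
\newcommand\sO{{\mathcal O}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\vol{\mathop{\rm vol}\nolimits}
\newcommand\reg{\mathop{\rm reg}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{examp}[theorem]{Example}
\newtheorem{pargrph}[theorem]{}
\newenvironment{remark}{\begin{re}\em}{\end{re}}
\newenvironment{example}{\begin{examp}\em}{\end{examp}}
\newenvironment{prgrph}[1]{\begin{pargrph}{\bf #1.}\em\ }{\end{pargrph}}

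\begin{document}

\title{Castelnuovo Bounds for Higher Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Let $X\subset\pn{n+r}$ be a nondegenerate connected complex projective
manifold of dimension $n$, codimension $r\ge1$ and degree $d$, and let
$L:=\sO_X(1)$. When $X$ is a curve, Castelnuovo's theory shows that
$H^1(X,tL)=0$ for $t\ge d/r$. Beltrametti, Howard, Schneider and Sommese
\cite[(4.14)]{BHSS} raised the possibility that such a bound forces
$h^0(tL)=\chi(tL)$ in every dimension. They ruled it out with a product of
two curves, for which the bound fails by a factor of about $3/2$. The
following question remained.

\medskip
\noindent{\bf Problem.} For given $i\ge1$, how large must $t$ be, in terms of
$d$ and $r$, to guarantee that $H^i(X,tL)=0$?
\medskip

The best general answer known is due to Noma \cite{Noma} and to Kwak and Park
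\cite{KP}, who proved that $\reg\sO_X\le d-r$. This is one of the two halves of
the Eisenbud--Goto conjecture \cite{EG} for manifolds. The other half concerns
$H^1(\sJ_X(t))$, for which bounds linear in $d$ go back to Mumford \cite{BM}
and to Bertram, Ein and Lazarsfeld \cite{BEL}. For singular varieties no bound
polynomial in $d$ exists, by McCullough and Peeva \cite{MP}. Thus for manifolds
the answer was known to lie somewhere between $d/r$ and $d-r$.

We solve the problem up to a factor that depends only on $n$. For
$1\le i\le n-1$ the answer is neither of these, but
$$\frac{d}{r^{\,i/(i+1)}}.$$
For $i=n$ it is Castelnuovo's $d/r$. The value $i=0$ of the formula gives the
order of Mumford's bound for $H^1(\sJ_X(t))$.

The result comes from an intrinsic one. Put
$$\mu_i:=(K_X+(n+1)L)^i\cdot L^{n-i},\qquad C_n:=(n+1)^2(2n+1).$$
For a hypersurface of degree $d$ one has $\mu_i=d(d-1)^i$.

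In \S\ref{Low} we construct divisors of degree about $\mu_i^{1/(i+1)}$ on an
arbitrary subvariety of projective space. The estimates do not involve the
degree or the singularities of the subvariety.

In \S\ref{Vanishing} we prove the main results. Theorem (\ref{Intrinsic}) says
that
$$H^j(X,tL)=0\quad\text{for }\ j\ge i\ \text{ and }\
t\ge C_n\left\lceil\mu_i^{1/(i+1)}\right\rceil .$$
Theorem (\ref{Castelnuovo}) deduces that $t\ge4C_n\,d/r^{i/(i+1)}$ is enough.
Theorem (\ref{Powers}) is the corresponding statement for all powers of the
ideal sheaf $\sJ_X$.

In \S\ref{Examples} we give scrolls over hypersurfaces which attain these
bounds, up to a constant, for each $1\le i\le n-1$ and for all orders of
magnitude of $r$ and $d/r$.

In \S\ref{Genus} we show that the regularity of $\sO_X$ is controlled by the
square root of the sectional genus $g$ alone:
$$\reg\sO_X\le\left\lceil4C_n\sqrt{g+1}\,\right\rceil+n .$$
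In \S\ref{Forms} we extend the vanishing theorem to the bundles $\Omega^p_X$.
Their regularity is at most a constant times $\sqrt{g+d}$, where the bound of
\cite{Sch} is linear in $d$.

We do not determine the best constants, and for small $r$ the bound $d-r$ is
numerically better than ours. We prove nothing new about $H^1(\sJ_X(t))$.

The bound $d-r$ is obtained, apart from special cases, from Kodaira vanishing
on $X$. That method cannot give our results, since Roth varieties, which occur
in every large codimension, contain a line on which $K_X$ has degree $d-n-2$
\cite{Ilic}. We work instead on the blowing up of projective space along $X$,
as in \cite{BEL}. On any manifold mapping to it, the exceptional divisor splits
into two parts. The first is dominated by a divisor of low degree, and is
removed by induction on the dimension. The negativity caused by the second
comes from a map to $\pn{i-1}$ or $\pn i$, and does not affect cohomology above
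degree $i$. The induction is in the spirit of Fujita's proof of his vanishing
theorem \cite{Fujita}. For other partial vanishing theorems see \cite{DPS} and
\cite{Ku}.

\section{Background material}

All varieties are projective and defined over $\mathbb C$. Manifolds are
connected unless the contrary is stated.

\begin{prgrph}{Notation}
We use additive notation for line bundles and divisors alike, and write
$\equiv$ for numerical equivalence. A bundle is {\em spanned} if it is
generated by global sections. The hyperplane bundle of $\pn N$ is $H$. The
pullback of a line bundle under a morphism which is clear from the context is
denoted by the same letter. We write $\sJ_Y$ for the ideal sheaf of a subscheme
$Y\subset\pn N$, and ``snc'' for ``simple normal crossings''.

A sheaf $\sF$ on $\pn N$ is {\em $m$-regular} if $H^j(\sF(m-j))=0$ for all
$j>0$, and $\reg\sF$ is the least such $m$. The volume of a $\rat$-Cartier
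class $\xi$ on an irreducible variety $S$ is $\vol(S,\xi)$. It is a birational
invariant, does not decrease when an effective divisor is added, and equals
$\xi^{\dim S}$ when $\xi$ is nef \cite[\S2.2.C]{PAG}.
\end{prgrph}

\begin{prgrph}{The ramification bundle}\label{Ram}
Let $X\subset\pn N$ be a submanifold of dimension $n\ge1$ and codimension
$r=N-n\ge1$, with normal bundle $\sN$, and let $L:=H_X$. The bundle $\sN(-1)$
is a quotient of $T_{\pn N}(-1)_X$, so it is spanned. Hence so is
$$A:=\det(\sN(-1))=K_X+(n+1)L .$$
If $X$ is not a linear space then $A$ is ample \cite[(7.2.1)]{Book}. We put
$\mu_i:=A^i\cdot L^{n-i}$, and we let $\gamma_i$ be the least positive integer
with
$$\gamma_i^{\,i+1}\ge\mu_i .$$
Thus $\mu_0=d$ and $\mu_1=2g-2+2d$, where $g$ is the sectional genus.

Let $\sigma:P\to\pn N$ be the blowing up along $X$, with exceptional divisor
$E$. (If $r=1$ then $P=\pn N$ and $E=X$.) On $E$, the line bundle $E-H$ is a
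subbundle of $\sigma^*\sN(-1)$. The quotient is spanned, and so is its
determinant. In other words,
\begin{equation}\label{G}
G:=A+H-E\quad\text{is a spanned line bundle on }E.
\end{equation}
\end{prgrph}

\begin{prgrph}{Adjoint classes}
We call a $\rat$-divisor class $M$ on a manifold $V$ {\em adjoint} if
$$M\equiv K_V+\Delta+B,$$
where $B$ is an ample $\rat$-divisor and $\Delta$ is a $\rat$-divisor with snc
support and coefficients in $[0,1)$. We refer to $\Delta$ as a {\em boundary}
of $M$. Allowing the coefficient $1$ gives the same notion, because a small
multiple of $\Delta$ can be moved into $B$. The sum of an adjoint class and a
nef class is adjoint, with the same boundary.
\end{prgrph}

The next two lemmas are standard consequences of the Kawamata--Viehweg theorem
and the adjunction formula.

\begin{lemma}\label{KV}
Let $M$ be a line bundle on a manifold $V$.
\begin{enumerate}
\item If $M+c\,\varphi^*\sO(1)$ is adjoint for some morphism
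$\varphi:V\to\pn q$ and some integer $c$, then $H^j(V,M)=0$ for $j>q$.
\item Let $M$ be adjoint with boundary $\Delta$. Let $\nu:V'\to V$ be a
birational morphism of manifolds such that the union $\Sigma$ of the
exceptional locus and the support of $\nu^*\Delta$ is snc. Then there is an
adjoint line bundle $M'$ on $V'$, with boundary supported on $\Sigma$, such that
$H^j(V',M'+\nu^*F)\cong H^j(V,M+F)$ for all $j$ and all line bundles $F$.
\end{enumerate}
\end{lemma}
\proof
In 1), the bundles $M+c\,\varphi^*\sO(1)$ have no higher cohomology for all
large $c$. Hence $R^j\varphi_*M=0$ for $j>0$, and the Leray spectral sequence
gives the result.

In 2), put $M':=\nu^*M+K_{V'/V}-\lfloor\nu^*\Delta\rfloor$. The multiplier
ideal of $\Delta$ is trivial, so local vanishing \cite[(9.4.1)]{PAG} gives
$R\nu_*M'=M$. Choose an effective exceptional divisor $F_0$ with $-F_0$
relatively ample. For small rational $\varepsilon>0$ the expression
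$$M'\equiv K_{V'}+(\{\nu^*\Delta\}+\varepsilon F_0)+(\nu^*B-\varepsilon F_0)$$
shows that $M'$ is adjoint.
\qed

\begin{lemma}\label{Filtration}
Let $M$ be an adjoint line bundle on $V$ with boundary $\Delta$. Let $D$ be an
effective $\rat$-divisor such that $\Delta+D$ has snc support, and put
$$M_D:=M-\lfloor\Delta+D\rfloor\subset M .$$
Then $M_D+D$ is adjoint with boundary $\{\Delta+D\}$. Moreover $M/M_D$ has a
finite filtration in which every quotient is a line bundle $Q$ on a component
$S$ of $D$, such that $Q+cD_S$ is adjoint on $S$ for some rational
$c\in(0,1]$.
\end{lemma}
\proof
The first assertion is clear. Let $c$ increase from $0$ to $1$. The divisor
$\lfloor\Delta+cD\rfloor$ starts at $0$ and changes at finitely many rational
values of $c$. At each of them it increases by a reduced divisor
$S_1+\cdots+S_p$ whose components do not occur in $\{\Delta+cD\}$. Subtract
these components one at a time. The quotient obtained at the $q$-th step is the
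restriction $Q$ to $S_q$ of
$$M-\lfloor\Delta+cD\rfloor+S_q+\cdots+S_p .$$
By adjunction,
$$Q+cD_{S_q}\equiv K_{S_q}+(\{\Delta+cD\}+S_{q+1}+\cdots+S_p)_{S_q}+B_{S_q},$$
and this class is adjoint.
\qed

We will produce divisors by means of the following criterion.

\begin{lemma}\label{Volume}
Let $W$ be a manifold of dimension $w$, let $H$ be a nef and big divisor on
$W$, and let $T=\sum m_\alpha T_\alpha$ be an effective divisor. Let
$2\le c\le w$, $b\ge0$ and $\theta\ge1$ be integers with
$\theta^c>\binom wc b$. Assume that for all rational $t\in[0,1]$,
\begin{equation}\label{VolHyp}
\sum_\alpha m_\alpha\vol(T_\alpha,\theta H-tT)\le
\binom{w-1}{c-1}\,b\,t^{c-1}\theta^{w-c}\,H^w .
\end{equation}
Then $\theta H-T$ is big.
\end{lemma}
\proof
By \cite[Theorem A and Corollary C]{BFJ}, the volume is of class $C^1$ on the
big cone, and its derivative at a big class $\xi$ in the direction of a prime
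divisor $S$ is $w$ times the restricted volume of $\xi$ along $S$. The
restricted volume is at most $\vol(S,\xi)$. Integrating (\ref{VolHyp}), we find
that as long as $\theta H-tT$ is big and $t\le1$,
$$\vol(W,\theta H-tT)\ge
\theta^{w-c}\Big(\theta^c-\binom wc b\,t^c\Big)H^w .$$
The right side is bounded below on $[0,1]$ by a positive number. Since the
volume is continuous, $\theta H-tT$ stays big up to $t=1$.
\qed

\section{Divisors of low degree on subvarieties}\label{Low}

We keep the notation of (\ref{Ram}). Our first inequality is a form of the
double point formula (compare \cite[\S9.3]{Fulton}). For $i=0$ it says that the
double point divisor $(d-n-2)L-K_X$ is nef.

\begin{prop}\label{Double}
Let $Y\subset X$ be an irreducible subvariety of dimension $w\ge i+1$. Then
$$A^i\cdot(A+L)\cdot L^{w-i-1}\cdot Y\le\mu_i\,(L^w\cdot Y).$$
\end{prop}
\proof
Let $\mathcal B$ be the blowing up of $X\times X$ along the diagonal, with
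exceptional divisor $\Theta$. The first projection $p:\mathcal B\to X$ is a
smooth morphism. Subscripts $1,2$ will indicate pullback from the two factors.

Secant lines define a morphism from $\mathcal B$ to the Grassmannian of lines
in $\pn N$. The tautological subbundle contains $-L_1$ as a subbundle and has
determinant $-L_1-L_2+\Theta$. Therefore the tautological quotient $\sQ$, which
is spanned, satisfies
$$c_{n+1}(\sQ)=\sum_{l=0}^{n+1}L_1^{\,n+1-l}(L_2-\Theta)^l .$$
The Segre class of the diagonal is $c(T_X)^{-1}=1+K_X+\cdots$. Thus the direct
image of $(-\Theta)^k$ on $X\times X$ is zero for $0<k<n$. For $k=n$ and
$k=n+1$ it is the class $-1$, respectively $-K_X$, on the diagonal. It follows
that in the cohomology of $X$,
\begin{align*}
p_*\big(A_2^i\cdot c_{n+1}(\sQ)\big)
&=\mu_iL^{i+1}-A^iL-A^i\big((n+1)L+K_X\big)\\
&=\mu_iL^{i+1}-A^i(A+L).
\end{align*}
The three terms in the first line come from $l=n-i$, $l=n$ and $l=n+1$. Now
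intersect with $L^{w-i-1}\cdot Y$. The result is nonnegative, since $p^*Y$ is
effective and $\sQ$, $A_2$, $L_1$ are spanned.
\qed

For subvarieties not contained in $X$ we need the next result. Its point is
that no assumption is made on how the two varieties meet, other than on the
dimension of the intersection. The auxiliary fiber product plays the role of
the join in the refined B\'ezout theorem \cite[\S12.3]{Fulton}.

\begin{prop}\label{Small}
Let $R\subset\pn N$ be smooth, possibly disconnected, of pure dimension $\rho$
and degree $b$. Let $h:W\to\pn N$ be a generically finite morphism from a
manifold of dimension $w$. Assume that
$$\dim(R\cap h(W))\le w-c,\qquad 2\le c\le w,$$
and that $\sJ_R\cdot\sO_W=\sO_W(-T)$ for a divisor $T$. Then $\theta H-T$ is
big for every positive integer $\theta$ with $\theta^c>\binom wc b$.
\end{prop}
\proof
Write $T=\sum m_\alpha T_\alpha$. Choose coordinates
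$x_0,\ldots,x_\rho,y_1,\ldots,y_{N-\rho}$ on $\pn N$ so that the $x$'s define a
finite morphism $R\to\pn\rho$ which is \'etale at the generic point of each
$h(T_\alpha)$. This morphism is flat of degree $b$.

The common zeros of the $x$'s on $W$ are disjoint from $T$. After blowing up
$W$ away from $T$, we may assume that the $x$'s generate an invertible subsheaf
$H'\subset H$, equal to $H$ near $T$. They then define a morphism
$W\to\pn\rho$, and
$$U:=W\times_{\pn\rho}R$$
is finite and flat of degree $b$ over $W$. On $U$ the pullback of $\sO_R(1)$ is
$H'$. So the coordinate $y_l$ on $R$ gives a section $y_l'$ of $H'\subset H$.
Let $\mathcal I\subset\sO_U$ be the ideal defined by the sections
$$y_l-y_l'\in H^0(U,H),\qquad 1\le l\le N-\rho .$$
At a point where $H'\ne H$, all the $x$'s and all the $y'_l$ vanish as sections
of $H$, while some $y_l$ does not. So $\mathcal I$ is trivial there. Where
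$H'=H$, the equations $y_l=y'_l$ say that the two maps $U\to\pn N$ agree. Hence
$\mathcal I$ defines the subscheme $W\times_{\pn N}R$, which maps
isomorphically onto the scheme $T$. In particular $\mathcal I$ contains the
ideal of the preimage of $T$. By the choice of coordinates, $U\to W$ is \'etale
at each generic point of this subscheme.

Let $W'$ be a resolution of $U_{\rm red}$, possibly disconnected, on which
$\mathcal I$ becomes the ideal of a divisor $T'$. Let $\pi:W'\to W$ be the
induced map. Its total degree is at most $b$, and we have shown the following.
\begin{enumerate}
\item $H-T'$ is spanned and $\pi^*T-T'$ is effective.
\item For each $\alpha$ there is a component $T'_\alpha$ of $T'$ which maps
birationally to $T_\alpha$ and has multiplicity $m_\alpha$ both in $T'$ and in
$\pi^*T$.
\end{enumerate}
Consider the nonnegative numbers
$$a_l:=T'\cdot H^{w-1-l}\cdot(H-T')^l,\qquad 0\le l\le w-1 .$$
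Their sum is $H^w-(H-T')^w$, computed on $W'$. So each of them is at most
$b\delta$, where $\delta$ denotes $H^w$ computed on $W$. Also $a_l=0$ for
$l<c-1$, because $T'$ maps into $R\cap h(W)$.

Let $t\in[0,1]$ be rational. The divisor $\pi^*T-T'$ does not contain
$T'_\alpha$, and $\theta H-tT'=(\theta-t)H+t(H-T')$ is nef. Therefore
\begin{align*}
\sum_\alpha m_\alpha\vol(T_\alpha,\theta H-tT)
&\le\sum_\alpha m_\alpha\vol(T'_\alpha,\theta H-tT')
 \le T'\cdot(\theta H-tT')^{w-1}\\
&\le b\delta\sum_{l\ge c-1}\binom{w-1}{l}t^l(\theta-t)^{w-1-l}\\
&\le b\delta\binom{w-1}{c-1}t^{c-1}\theta^{w-c}.
\end{align*}
The last step uses $\binom{w-1}{l}\le\binom{w-1}{c-1}\binom{w-c}{l-c+1}$. Now
Lemma (\ref{Volume}) applies.
\qed

The two propositions combine into a statement about every subvariety of
$\pn N$.

\begin{theorem}\label{Divisors}
Let $1\le i\le n$, and let $Y\subset\pn N$ be an irreducible subvariety of
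dimension $w$. Let $R\subset X$ be the intersection of
\begin{enumerate}
\item $i$ general members of $|A|$, if $Y\not\subset X$;
\item $i+1$ general members of $|A|$, if $Y\subset X$.
\end{enumerate}
Then there is a resolution $W\to Y$ with $\sJ_R\cdot\sO_W=\sO_W(-T)$, such that
$v\gamma_iH-T$ is $\rat$-linearly equivalent to an effective $\rat$-divisor for
every integer $v\ge w$.
\end{theorem}
\proof
In both cases $R\cap Y$ has codimension at least $c:=i+1$ in $Y$. If it is
empty then $T=0$ and there is nothing to prove. So assume it is not. Then
$2\le c\le w$, and $\theta:=v\gamma_i$ satisfies
$$\theta^c>\binom wc\gamma_i^{\,c}\ge\binom wc\mu_i .$$

In case 1), $R$ is smooth of degree $\mu_i$ by Bertini's theorem, and
Proposition (\ref{Small}) gives the result.

In case 2), fix a resolution $W_0\to Y$ before choosing the members of $|A|$.
Their pullbacks meet transversally along a smooth $\Gamma\subset W_0$ of
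codimension $c$. By Proposition (\ref{Double}),
$$\Gamma\cdot H^{w-c}=A^{c}\cdot H^{w-c}\le\mu_iH^w .$$
Let $W$ be the blowing up of $W_0$ along $\Gamma$. Then
$T\cong\Gamma\times\pn i$, and $\xi:=(A-T)_T$ is the pullback of
$\sO_{\pn i}(1)$. On $T$ we have $\theta H-tT=\theta H+t\xi-tA$. Since $A$ is
spanned, the left side of (\ref{VolHyp}) is at most
$$(\theta H+t\xi)^{w-1}\cdot T
=\binom{w-1}{c-1}t^{c-1}\theta^{w-c}\,\Gamma\cdot H^{w-c}.$$
So Lemma (\ref{Volume}) applies with $b=\mu_i$.
\qed

\section{Some general vanishing results}\label{Vanishing}

We continue with the notation of (\ref{Ram}). To make the induction work we
prove a statement about all manifolds mapping to the blowing up $P$.

\begin{theorem}\label{General}
Let $1\le i\le n$ and $a\ge1$ be integers. Let $f:V\to P$ be any morphism from
a manifold of dimension $v$, and let $M$ be an adjoint line bundle on $V$. Then
$$H^j(V,M+kH-aE)=0\quad\text{for }\ j>i\ \text{ and }\
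k\ge a\gamma_i\binom{v+1}2 .$$
\end{theorem}
\proof
We argue by induction on $v$. There is nothing to prove if $v\le i$, so let
$v\ge i+1\ge2$. Put $\theta:=av\gamma_i$. Then
\begin{equation}\label{Room}
k-\theta\ge a\gamma_i\binom v2\ge a .
\end{equation}
Let $Y:=\sigma(f(V))$, and take $R$, $W$ and $T$ as in Theorem
(\ref{Divisors}). That theorem gives a $\rat$-divisor $D$ on $W$ with
$$D\ge aT,\qquad D\equiv\theta H .$$
By Lemma (\ref{KV}), 2), we may replace $V$ by a higher birational model. So we
can assume that $V\to Y$ factors through $W$, and we pull $D$ and $T$ back to
$V$. We can also assume that $\Delta+D$ has snc support, where $\Delta$ is the
boundary of $M$. If $Y\not\subset X$, so that $f^*E$ is a divisor, we arrange
the same for $\Delta+D+f^*E$.

Apply Lemma (\ref{Filtration}) to $M$ and $D$. Each quotient $Q$ of the
filtration lives on a manifold $S$ of dimension $v-1$, and $Q+c\theta H$ is
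adjoint for some $c\le1$. Hence $Q+\theta H$ is an adjoint line bundle. By
(\ref{Room}) and the induction hypothesis, $H^j(S,Q+kH-aE)=0$ for $j>i$.
Consequently
$$H^j(V,M_D+kH-aE)\longrightarrow H^j(V,M+kH-aE)$$
is surjective for $j>i$. Since $\lfloor\Delta+D\rfloor\ge aT$, the inclusion
$M_D\subset M$ factors through $M_D+aT$.

Put $M_1:=M_D+(k-a)H$. This line bundle is adjoint, with boundary
$\{\Delta+D\}$, because $M_D+\theta H$ is and $k-a\ge\theta$. It now suffices
to show that
\begin{equation}\label{Goal}
H^j\big(V,M_1+a(H-E+T)\big)=0\quad\text{for }j>i .
\end{equation}

{\em Case 1: $Y\subset X$.} Here $f(V)\subset E$. The $i+1$ sections of $A$
that define $R$ generate the line bundle $A-T$ on $V$. Thus
$A-T=\varphi^*\sO(1)$ for a morphism $\varphi:V\to\pn i$. With $G$ as in
(\ref{G}),
$$M_1+a(H-E+T)=(M_1+aG)-a\,\varphi^*\sO(1).$$
As $M_1+aG$ is adjoint, (\ref{Goal}) follows from Lemma (\ref{KV}), 1).

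{\em Case 2: $Y\not\subset X$.} Since $\sJ_X\subset\sJ_R$, the divisor
$Z:=f^*E-T$ is effective, and
$$\sO_Z(-T)=(\sJ_R\cdot\sO_V)/(\sJ_X\cdot\sO_V).$$
Let $S$ be a component of $Z$, so that $f(S)\subset E$. The sheaf $\sJ_R/\sJ_X$
is a quotient of $\sO_X(-A)^{\oplus i}$. Hence $(A-T)_S$ is generated by $i$
sections, and equals $\varphi^*\sO(1)$ for a morphism
$\varphi:S\to\pn{i-1}$. On $S$ we then have
$$H+\varphi^*\sO(1)-Z=H+A-E=G .$$

Apply Lemma (\ref{Filtration}) to $M_1$ and the integral divisor $aZ$. We get a
filtration of $M_1\otimes\sO_{aZ}$ whose quotients are line bundles $Q$ on
components $S$ of $Z$, with $Q+caZ_S$ adjoint for some $c\in(0,1]$. Then
$$Q+aH+a\,\varphi^*\sO(1)=(Q+caZ_S)+caG+(1-c)a\big(H+\varphi^*\sO(1)\big)$$
is adjoint as well. By Lemma (\ref{KV}), 1), $H^j(S,Q+aH)=0$ for $j\ge i$.
Therefore $(M_1+aH)\otimes\sO_{aZ}$ has no cohomology in degrees $\ge i$. The
adjoint bundle $M_1+aH$ has no higher cohomology. So the exact sequence
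$$0\to M_1+aH-aZ\to M_1+aH\to(M_1+aH)\otimes\sO_{aZ}\to0$$
gives (\ref{Goal}).
\qed

\begin{theorem}\label{Powers}
Let $X\subset\pn N$ be a submanifold of dimension $n$ and codimension $r\ge1$.
Let $1\le i\le n$ and $s\ge1$. Then
$$H^j(\pn N,\sJ_X^s(t))=0\quad\text{for }\ j>i\ \text{ and }\
t\ge(r+s-1)\binom{N+1}2\gamma_i-N .$$
\end{theorem}
\proof
The line bundle $M:=K_P+H=-NH+(r-1)E$ is adjoint on $P$, since
$H-\varepsilon E$ is ample for small $\varepsilon>0$. With $a:=r+s-1$ and
$k:=t+N$ we have $M+kH-aE=tH-sE$. Now use Theorem (\ref{General}) with $V=P$,
together with $R\sigma_*\sO_P(-sE)=\sJ_X^s$ \cite[(4.3.16)]{PAG}.
\qed

We can now prove the results stated in the introduction. Recall that
$C_n=(n+1)^2(2n+1)$.

\begin{theorem}\label{Intrinsic}
Let $L$ be a very ample line bundle on a manifold $X$ of dimension $n$, and let
$1\le i\le n$. Let $\gamma_i$ be the least positive integer with
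$\gamma_i^{\,i+1}\ge(K_X+(n+1)L)^i\cdot L^{n-i}$. Then
$$H^j(X,tL)=0\quad\text{for }\ j\ge i\ \text{ and }\ t\ge C_n\gamma_i .$$
\end{theorem}
\proof
Using $2n+2$ general sections of $L$, embed $X$ in $\pn{2n+1}$. The image may
be degenerate, which does no harm. For $j\ge1$ and $t\ge0$ the group
$H^j(X,tL)$ injects into $H^{j+1}(\sJ_X(t))$. Apply Theorem (\ref{Powers}) with
$s=1$, $r=n+1$ and $N=2n+1$.
\qed

\begin{theorem}\label{Castelnuovo}
Let $X\subset\pn{n+r}$ be a nondegenerate manifold of dimension $n$,
codimension $r\ge1$ and degree $d$, and let $1\le i\le n$. Then
$$H^j(X,\sO_X(t))=0\quad\text{for }\ j\ge i\ \text{ and }\
t\ge4C_n\,\frac{d}{r^{\,i/(i+1)}} .$$
In particular $h^0(\sO_X(t))=\chi(\sO_X(t))$ for $t\ge4C_n\,d/\sqrt r$.
\end{theorem}
\proof
Castelnuovo's bound \cite{Harris} for a curve section gives
\begin{equation}\label{CastelGenus}
g\le\sum_{k\ge1}\max\{0,\,d-1-kr\}\le\frac{(d-1)^2}{2r}.
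\end{equation}
Since $d>r$, we get $\mu_1=2g-2+2d\le3d^2/r$. The positive numbers $\mu_i$ form
a log-concave sequence, by the inequalities of Khovanskii and Teissier
\cite[\S1.6]{PAG}. Hence $\mu_i\le d(\mu_1/d)^i\le d(3d/r)^i$, and so
\begin{equation}\label{MuBound}
\mu_i^{1/(i+1)}\le\frac{3d}{r^{\,i/(i+1)}} .
\end{equation}
Using $d>r$ again, $\gamma_i\le4d/r^{i/(i+1)}$. Now apply Theorem
(\ref{Intrinsic}).
\qed

\section{Examples}\label{Examples}

The first example shows that for $i\le n-1$ the theorems of \S\ref{Vanishing}
are best possible, apart from the value of the constant. We write $x\asymp y$
when $x/y$ is bounded above and below by positive numbers depending only on
$n$.

\begin{example}\label{Scrolls} (scrolls over hypersurfaces)
Fix $1\le i\le n-1$, and integers $m>a\ge1$ with $m\ge2i+4$. Let
$Y\subset\pn{i+1}$ be a smooth hypersurface of degree $m$, and put
$$\sE:=\sO_Y(1)^{\oplus(n-i)}\oplus\sO_Y(a),\qquad X:={\mathbb P}(\sE).$$
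Then $\dim X=n$, and the tautological bundle $L$ is very ample. Embed $X$ by
the complete system $|L|$.

The degree $d$ is $m$ times the complete symmetric polynomial of degree $i$ in
the $n-i+1$ numbers $1,\ldots,1,a$. Since $a<m$, we find
$$ma^i\le d\le\binom ni ma^i,\qquad
n+r+1=(n-i)(i+2)+\binom{a+i+1}{i+1}.$$
As $(n-i)(i+2)\ge n+1$, it follows that
$$r\asymp a^{i+1},\qquad \frac dr\asymp\frac ma,\qquad
\frac d{r^{\,i/(i+1)}}\asymp m .$$
In particular $r$ and $d/r$ can independently be given any order of magnitude.

For $t\ge0$ we have $H^j(X,tL)=H^j(Y,S^t\sE)$, which is zero unless $j=0$ or
$j=i$. The bundle $S^t\sE$ has $\sO_Y(t)$ as a direct summand, and
$K_Y=\sO_Y(m-i-2)$. Therefore, for
$$t=m-i-2\ \asymp\ \frac d{r^{\,i/(i+1)}},$$
we have $H^i(X,tL)\ne0$ and $h^0(tL)\ne\chi(tL)$.

So Theorem (\ref{Castelnuovo}) is sharp up to the constant. By
(\ref{MuBound}), so is Theorem (\ref{Intrinsic}). Taking $i=1$, we see that in
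every dimension $n\ge2$ the bound $d/r$ fails by a factor of order $\sqrt r$.
\end{example}

The top cohomology group behaves as it does for curves.

\begin{example}\label{Top} (divisors on rational normal scrolls)
For every $X$ we have $(K_X-tL)\cdot L^{n-1}=2g-2-(n-1+t)d$. By
(\ref{CastelGenus}) this is negative when $t\ge d/r$, and then $H^n(X,tL)=0$ by
duality.

Conversely, let $r\ge n+1$. Take a smooth rational normal scroll of dimension
$n+1$ and degree $r$ in $\pn{n+r}$, with fiber class $F$. Let $X$ be its
intersection with a general hypersurface of degree $m\ge n+1$. Then $d=mr$ and
$K_X=(m-n-1)L+(r-2)F$. Hence $H^n(X,tL)\ne0$ for $t=d/r-n-1$.
\end{example}

\section{The bound by the sectional genus}\label{Genus}

For $i=1$, Theorem (\ref{Intrinsic}) involves $\sqrt{g+d}$. Adjunction theory
allows us to remove the degree.

\begin{theorem}\label{GenusThm}
Let $L$ be a very ample line bundle on a manifold $X$ of dimension $n$, with
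sectional genus $g$. Then
$$H^j(X,tL)=0\quad\text{for }\ j\ge1\ \text{ and }\ t\ge4C_n\sqrt{g+1}.$$
\end{theorem}
\proof
Suppose first that $(X,L)$ is a scroll ${\mathbb P}(\sE)$ over a curve $C$,
which then has genus $g$. This includes the case $n=1$. Let $\sF$ be a quotient
bundle of $\sE$ of least slope $\lambda$; note that $\lambda>0$. The
submanifold ${\mathbb P}(\sF)\subset X$ has degree $\deg\sF$ and sectional
genus $g$. Thus $2g\le(\deg\sF)^2$, and $\lambda\ge\sqrt{2g}/n$. Every quotient
bundle of $S^t\sE$ has slope at least $t\lambda$, which exceeds $2g-2$ for
$t\ge n\sqrt{2g}$. For such $t$ we get $H^j(X,tL)=H^j(C,S^t\sE)=0$ for all
$j\ge1$.

The assertion is clear for linear spaces, quadrics and the Veronese surface. In
all remaining cases $n\ge2$ and $K_X+(n-1)L$ is nef \cite[\S7.2]{Book}. On a
smooth surface section $S$ we then have
$$0\le(K_S+L_S)^2=K_S^2+4g-4-d .$$
If $K_S\cdot L_S\ge0$ then $d\le2g-2$. Otherwise $S$ has negative Kodaira
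dimension, so $K_S^2\le9$. Either way $d\le4g+5$. Hence $\mu_1\le10g+8$ and
$\gamma_1\le4\sqrt{g+1}$, and Theorem (\ref{Intrinsic}) finishes the proof.
\qed

\begin{corollary}\label{Reg}
With $X$ and $L$ as above, put $m:=\lceil4C_n\sqrt{g+1}\,\rceil+n$. Then
$\sO_X$ is $m$-regular. The ring $\bigoplus_{t\ge0}H^0(X,tL)$ is generated in
degrees at most $m$, and $tL$ is normally generated for every $t\ge m$.
\end{corollary}
\proof
The first assertion restates Theorem (\ref{GenusThm}). By Mumford's theorem
\cite[(1.8.5)]{PAG} it implies that $H^0(tL)\otimes H^0(kL)\to H^0((t+k)L)$ is
onto for $t\ge m$ and $k\ge0$. This gives the other two.
\qed

\begin{remark}
Example (\ref{Scrolls}) with $i=1$, together with (\ref{CastelGenus}), shows
that the order $\sqrt g$ cannot be lowered, however large the codimension is.
To compare with the bound $d-r$ of \cite{Noma} and \cite{KP}, note that
(\ref{CastelGenus}) gives $g+1\le(d-r)+(d-r)^2/(2r)$. So Corollary (\ref{Reg})
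bounds $\reg\sO_X$ by a constant depending on $n$ times
$$\sqrt{d-r}+\frac{d-r}{\sqrt r}.$$
\end{remark}

\section{Differential forms}\label{Forms}

Because Theorem (\ref{Powers}) holds for all powers of $\sJ_X$, it also
controls the bundles of forms.

\begin{theorem}
In the situation of Theorem {\rm(\ref{Intrinsic})}, for every $0\le p\le n$,
$$H^j(X,\Omega_X^p\otimes tL)=0\quad\text{for }\ j\ge i\ \text{ and }\
t\ge2C_n\gamma_i .$$
In particular $\reg\Omega_X^p\le2C_n\lceil\sqrt{2g+2d}\,\rceil+n$.
\end{theorem}
\proof
Embed $X$ in $\pn N$ with $N=2n+1$, as before. The conormal sequence gives an
exact complex
$$0\to S^p\sN^*\to S^{p-1}\sN^*\otimes\Omega^1_{\pn N}\to\cdots\to
\sO_X\otimes\Omega^p_{\pn N}\to\Omega^p_X\to0 .$$
The Koszul complex resolves each $\Omega^q_{\pn N}$ on the left by sums of line
bundles $\sO(-l)$ with $0\le l\le N+1$. So it is enough to show that
$$H^j\big(X,S^s\sN^*(t-l)\big)=0\quad\text{for }\
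0\le s\le p,\ \ 0\le l\le N+1,\ \ j\ge i+s .$$
We have $S^s\sN^*=\sJ_X^s/\sJ_X^{s+1}$. Moreover
$$t-l\ge(2n+2)\binom{N+1}2\gamma_i-N-1\ge(2n+1)\binom{N+1}2\gamma_i-N .$$
Thus Theorem (\ref{Powers}) applies in degree $t-l$ to
$\sJ_X,\ldots,\sJ_X^{n+1}$, and gives $H^{j+1}(\sJ_X^{s+1}(t-l))=0$. For
$s\ge1$ it also gives $H^j(\sJ_X^s(t-l))=0$, since then $j>i$. For $s=0$ the
latter group is $H^j(\sO_{\pn N}(t-l))$, which is zero as well.
\qed

\end{document}
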